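\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}

\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\mL}{\mathbb{L}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\wtM}{\widetilde{M}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\st}{\mathrm{st}}

\begin{document}

\title{The Borel Conjecture for Cantor bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Cantor bundle is the suspension, over a closed manifold, of an action of the fundamental group on a compact totally disconnected space. Suppose that the base is smooth and aspherical, has dimension at least five, and has a fundamental group satisfying the Farrell--Jones Conjecture. We prove that every homotopy equivalence from a matchbox manifold to such a bundle is homotopic to a homeomorphism. No assumption is made on the action. It follows that a minimal bundle with a simply connected leaf is determined up to homeomorphism by its return equivalence class, among all minimal matchbox manifolds with contractible holonomy covers. The proof develops handle theory and surgery for matchbox manifolds, with obstructions in the $K$-theory and $L$-theory of the crossed product ring of the action.
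\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

A \emph{matchbox manifold} of dimension $n$ is a compact metrizable space which is locally the product of $\mR^n$ with a compact totally disconnected space. Its path components are called \emph{leaves}, and it is \emph{minimal} if every leaf is dense. Connectedness and smoothness along the leaves are usually included in the definition, but we will not need them. Solenoids, tiling spaces, and many exceptional minimal sets of foliations are spaces of this kind.

The dynamics of a minimal matchbox manifold is recorded by the holonomy pseudogroup on a transversal. Two such spaces are \emph{return equivalent} if these pseudogroups become conjugate after the transversals are suitably shrunk. Homeomorphism implies return equivalence \cite[Theorem~1.1]{CHL}, and Clark, Hurder and Lukina asked when the converse holds. In dimension one it holds for orientable spaces, by Aarts and Oversteegen \cite{AO}. In higher dimensions it was proved in \cite{CHL} for toroidal solenoids, and in the following case. A closed aspherical manifold is \emph{strongly Borel} if each of its finite covers is determined up to homeomorphism by its homotopy type.

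\begin{thm}\cite[Theorem~1.5]{CHL}\label{thm-CHL}
Two weak solenoids over strongly Borel manifolds of equal dimension, each having a simply connected leaf, are homeomorphic whenever they are return equivalent.
\end{thm}

The proof depends on equicontinuity. This turns a return equivalence into an isomorphism between the fundamental groups of finite covers of the two bases, to which the Borel Conjecture for closed manifolds applies. The recent work of Hurder and Lukina \cite{HL} on mapping class groups of solenoids uses the same reduction. Clark and Sadun \cite{CS} proved the converse for tiling spaces which admit arbitrarily small cocycles, and showed that such cocycles need not exist. Julien and Sadun \cite{JS} described the homeomorphisms between uniquely ergodic tiling spaces. In general, a return equivalence gives no homomorphism of groups and no closed manifold to work with.

In this paper we prove the Borel Conjecture for the matchbox manifolds themselves, for the following class of spaces.

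\begin{defn}\label{def-bundle}
Let $M$ be a closed connected manifold, and let $G=\pi_1(M)$ act on a non-empty compact metrizable totally disconnected space $X$. The quotient $\fM=(\wtM\times X)/G$ by the diagonal action is a \emph{Cantor bundle} over $M$.
\end{defn}

Weak solenoids are the Cantor bundles of minimal equicontinuous actions on Cantor sets. Euclidean tiling spaces of finite local complexity are Cantor bundles over tori \cite{SW}.

\begin{defn}\label{def-FJ}
A group $G$ is a \emph{Farrell--Jones group} if the assembly maps for the family of virtually cyclic subgroups are isomorphisms in non-connective $K$-theory and in $L^{\langle-\infty\rangle}$-theory, with coefficients in every additive $G$-category, respectively every additive $G$-category with involution \cite{BR,BL10}.
\end{defn}

The class contains the hyperbolic groups, the CAT(0) groups, the solvable groups, and the lattices in virtually connected Lie groups. It is closed under finite products. See \cite{BL12} and the survey \cite{Lueck}. Our main result is:

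\begin{thm}\label{thm-main1}
Let $M$ be a closed smooth aspherical manifold of dimension $n\geq5$ whose fundamental group is a Farrell--Jones group. Let $\fM$ be any Cantor bundle over $M$, and let $\fN$ be any matchbox manifold. Then every homotopy equivalence $\fN\to\fM$ is homotopic to a homeomorphism.
\end{thm}

The action need not be minimal, free, equicontinuous or amenable, and it need not preserve a measure. The space $\fN$ is not assumed to fiber over a manifold. When $X$ is a point, the statement is the usual topological rigidity of $M$. For the question of \cite{CHL} we obtain:

\begin{thm}\label{thm-main2}
Let $M$ be as in Theorem~\ref{thm-main1}, and let $\fM$ be a minimal Cantor bundle over $M$ with a simply connected leaf. Let $\fN$ be a minimal matchbox manifold whose leaves have contractible holonomy covers. Then $\fM$ and $\fN$ are homeomorphic if and only if they are return equivalent.
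\end{thm}

The condition on $\fN$ holds if its leaves are contractible. It also holds if $\fN$ is a minimal Cantor bundle with a simply connected leaf over any closed aspherical manifold. So, for these bases, equicontinuity is removed from Theorem~\ref{thm-CHL}, and rigidity is required of only one of the two bases.

If there is no simply connected leaf, the holonomy can forget part of the topology of the leaves. The remedy is to use the groupoid $\Pi_T(\fN)$ of homotopy classes of paths with both ends in a transversal $T$. Write $(G\ltimes X)|U$ for the restriction of the transformation groupoid to a subset $U\subset X$.

\begin{thm}\label{thm-main3}
Let $M$ be as in Theorem~\ref{thm-main1}, and let $\fM=(\wtM\times X)/G$ be any minimal Cantor bundle over $M$. For a minimal matchbox manifold $\fN$ with aspherical leaves, the following are equivalent:
\begin{enumerate}
\item $\fN$ is homeomorphic to $\fM$;
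\item $\fN$ is homotopy equivalent to $\fM$;
\item $\Pi_T(\fN)\cong(G\ltimes X)|U$ as topological groupoids, for some non-empty transversal $T$ and some clopen set $U\subset X$.
\end{enumerate}
\end{thm}

The proof follows the classical route from the Farrell--Jones Conjecture to the Borel Conjecture, as in \cite{BL12}, with the group ring replaced by the crossed product $C(X,\mZ)\rtimes G$. The classical theorems do not apply to $\fM$, which is in general not locally connected, and applying them leaf by leaf gives no continuity across the leaves. We therefore carry out handle theory and surgery with compact totally disconnected families of handles. General position lets us perform each move on a whole family at once, and for this reason no decomposition of the action into towers is needed. A new kind of torsion appears, coming from permutations of a family of handles. We show that such permutations and changes of sign account for all of $K_1$.

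Several of the ideas have predecessors. Transversely constant structures are familiar from \cite{ALM,Sullivan} and from tiling theory. Infinite families of handles are used in the bounded surgery of Ferry and Pedersen \cite{FP}. The $K$-theory spectrum of a category of clopen sets was studied by Li \cite{Li}. Attie and Cappell \cite{AC} have proposed surgery theories for foliations of manifolds, and have stated Borel conjectures in that setting; we use none of their results.

Sections~\ref{sec-forms} and~\ref{sec-return} reduce the theorems to a statement about equivariant families of manifolds over $X$. Section~\ref{sec-ring} contains the algebra, Section~\ref{sec-handles} the $h$-cobordism theorem, and Section~\ref{sec-surgery} the surgery. The proofs are completed in Section~\ref{sec-proofs}. Section~\ref{sec-examples} gives examples and describes the limits of the results.

\section{Standard forms for matchbox manifolds}\label{sec-forms}

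From now on $M$ is a closed connected smooth aspherical $n$-manifold, and $G=\pi_1(M)$ acts on $X$ as in Definition~\ref{def-bundle}. Note that $G$ is torsion-free. We put $E_0=\wtM\times X$, so that $\fM=E_0/G$.

\begin{defn}\label{def-family}
A \emph{family} of dimension $m$ is a principal $G$-covering space $E$ of a compact metrizable space, with an equivariant map $b\colon E\to X$, such that $E$ is covered by \emph{boxes}. A box is an open set identified over $X$ with $U\times T$, where $U\subset\mR^m$ is open and $T\subset X$ is clopen. The manifolds $E_x=b^{-1}(x)$ are the \emph{fibers}. Maps between families are equivariant and commute with $b$.
\end{defn}

Families with boundary or corners are defined in the same way. Every map of families is proper. A family of dimension zero is called a \emph{basis}. Every basis has the form $G\times T$, where $T$ is a finite disjoint union of clopen subsets of $X$. A \emph{sub-basis} is an invariant clopen subset of a basis.

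A map between boxes is \emph{tame} if it is locally of the form $(u,x)\mapsto(a(u),x)$. A \emph{tame structure} is an invariant atlas of boxes with tame transition maps. It is \emph{smooth} if the maps $a$ are smooth. Functions, homotopies, vector fields and bundles are called tame if they are equivariant and locally independent of $x$. Tangent bundles and microbundles are taken along the fibers. The family $E_0$ has an obvious smooth tame structure.

\begin{lemma}\label{lem-product}
Let $O$ be an open subset of a family, with a tame atlas, and let $K\subset O_x$ be compact. There are a neighborhood $V$ of $K$ in $O_x$, a clopen set $T\ni x$, and a tame open embedding $V\times T\to O$ which is the inclusion on $V\times\{x\}$. Any finite collection of tame objects is independent of the second coordinate once $V$ and $T$ are small enough.
\end{lemma}

\begin{proof}
Cover $K$ by the interiors of finitely many compact sets $K_i\subset O_x$, each lying in a box. For small $T$ the boxes give maps $K_i\times T\to O$. These agree on overlaps when $T$ is small enough, because the sets $K_i\cap K_j$ are compact and the transition maps are tame. Their union is injective on the slice over $x$, and is an open embedding near each point of $K\times\{x\}$. Since $O$ is Hausdorff, it is an open embedding near $K\times\{x\}$. The last assertion follows from compactness.
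\end{proof}

We will use Lemma~\ref{lem-product} in two ways.

\emph{Choices over a basis.} A path, disc, framing or homotopy chosen in the fiber of one element of a basis $S$ persists for all nearby elements. So if such a choice is possible for each element of $S$, it can be made tamely for all of $S$. One cuts a compact open fundamental domain into finitely many clopen pieces, makes one choice on each, and extends by $G$.

\emph{Induction over boxes.} Choose finitely many boxes $U_i\times T_i$, each relatively compact in a larger box which is disjoint from its translates. Choose compact sets $D_i\subset U_i$ such that the translates of the sets $D_i\times T_i$ cover $E$. Suppose that a theorem about manifolds has the following relative form: data which are in good form near a closed set $C$ can be put in good form near $C\cup D$, without being changed near $C$ or outside a given neighborhood of the compact set $D$. Then the theorem holds for tame data on $E$. At stage $i$, cut $T_i$ into finitely many clopen pieces over which the data are constant, apply the theorem once for each piece, and extend by $G$. The data may include tame maps into $E$, since these are proper. Different pieces give disjoint boxes, so the cutting does not increase the number of stages.

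In this way a tame family has tame partitions of unity, and tame microbundles on it are homotopy invariant. A smooth tame family has tame collars and Morse functions. Tame maps into it can be made smooth and put in general position, by small changes relative to a closed set. In particular, a map from a family of dimension $p$ to one of dimension $m$ can be approximated by an embedding if $2p<m$, and by a self-transverse immersion if $2p=m$. Flows of tame vector fields are tame, so the isotopy extension theorem holds as well.

\begin{lemma}\label{lem-tame}
Every family without boundary has a tame structure.
\end{lemma}

\begin{proof}
Suppose that a tame atlas is given on an invariant neighborhood $O$ of a closed invariant set $C$. Let $\phi\colon\mR^m\times T\to E$ be a box disjoint from its translates, and let $D$ be the closed unit ball. It suffices to produce a tame atlas near $C\cup G\phi(D\times T)$.

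Fix $x\in T$. Let $K$ be a compact neighborhood of $\{u\in2D\mid\phi(u,x)\in C\}$ with $\phi(K\times\{x\})\subset O$. In the coordinates $\phi$, the product neighborhood of Lemma~\ref{lem-product} has the form $(u,y)\mapsto(e_y(u),y)$. Here the $e_y$ are embeddings of a neighborhood of $K$, depending continuously on $y$, and $e_x$ is the inclusion. By the deformation theorem of Edwards and Kirby \cite[Theorem~5.1]{EK}, for $y$ near $x$ there are homeomorphisms $h_y$ of $\mR^m$, continuous in $y$, with $h_x=\mathrm{id}$ and $h_y|K=e_y|K$.

Put $\phi'(u,y)=\phi(h_y(u),y)$. On the interior of $K$ this chart is compatible with the given atlas. If the clopen set $T_x\ni x$ is small, then $\phi'(\mathrm{int}(2D)\times T_x)$ contains $\phi(D\times T_x)$, and the compact set $Q_x=\phi'((2D\setminus\mathrm{int}\,K)\times T_x)$ misses $C$. Partition $T$ into finitely many clopen subsets of such sets $T_x$. Remove the translates of the corresponding sets $Q_x$ from $O$, and add the translates of the charts $\phi'$ restricted to $\mathrm{int}(2D)$.
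\end{proof}

From here on, all families and all data on them are tame unless the contrary is stated.

\begin{lemma}\label{lem-extend}
Let $E'$ be a family with contractible fibers. A map to $E'$ defined near a closed invariant subset $C$ of a family $E$ agrees near $C$ with a map defined on all of $E$. Consequently, any two families with contractible fibers are tamely homotopy equivalent.
\end{lemma}

\begin{proof}
Use induction over boxes. In one fiber the map extends over a neighborhood of the compact set $D_i$, since a contractible manifold is an absolute extensor. The image of this extension has a product neighborhood in $E'$, so the same formula works in nearby fibers. For the second assertion, apply the first to $E$ and to $E\times I$, and likewise to $E'$.
\end{proof}

\begin{lemma}\label{lem-smooth}
Let $W$ be a family of dimension at least $6$, possibly with boundary. Suppose that its tangent microbundle $\tau W$ is stably isomorphic to a vector bundle $\zeta$. Then $W$ has a smooth structure, with a stable isomorphism of vector bundles $TW\cong\zeta$ which is homotopic to the given isomorphism.
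\end{lemma}

\begin{proof}
We use the classification theorem of Kirby and Siebenmann \cite[Essay~IV, Theorem~4.1]{KS}. Let $U$ be a manifold of dimension at least $6$, smooth near a closed set $C$. Then any stable vector bundle reduction of $\tau U$ which extends the one given near $C$ is induced, up to homotopy relative to $C$, by a smooth structure extending the one given near $C$. Apply this in one box at a time. At each stage, cut off the homotopy outside a neighborhood of $D_i$. The reduction then remains globally defined, and agrees with the smooth structure on the part already treated.
\end{proof}

Fix a smooth triangulation of $M$ with ordered vertices, and lift it to $\wtM$. Products with simplices and cubes get their standard triangulations. A map into a triangulated manifold is \emph{transverse} if the preimage of each simplex is a manifold whose collared faces are the preimages of the faces, and the map is a product in the directions normal to each open simplex.

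\begin{lemma}\label{lem-transverse}
A face-preserving map $W\to E_0\times I^j$ is homotopic to one which is transverse on every fiber. The homotopy can be taken relative to any union of faces on which the map is already transverse.
\end{lemma}

\begin{proof}
Treat the orbits of simplices in order of increasing dimension. Over a neighborhood of one simplex, $W$ is a finite disjoint union of products of a manifold with a clopen subset of $X$. Apply the relative topological transversality theorem to each of these manifolds, and extend by $G$. That theorem holds in all dimensions \cite[Essay~III]{KS}, \cite[Section~9.5]{FQ}.
\end{proof}

\section{Return equivalence}\label{sec-return}

In this section we show that the hypotheses of the main theorems produce families with contractible fibers. No tameness is assumed here.

A \emph{transversal} of a matchbox manifold $\fN$ is a slice $\{u\}\times T$ of a chart. Sliding paths into nearby leaves makes $\Pi_T(\fN)$ an \'etale groupoid. It maps by a local homeomorphism onto the groupoid $\Hol_T(\fN)$ of germs of holonomy maps. This map is an isomorphism if the holonomy covers of the leaves are simply connected. Two minimal matchbox manifolds are return equivalent if their groupoids $\Hol_T$ are isomorphic for some non-empty transversals.

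\begin{prop}\label{prop-he}
Let $f\colon\fN\to\fM$ be a homotopy equivalence, where $\fN$ is a matchbox manifold. Then $\fN=E/G$ for a family $E$ with contractible fibers, and $f$ lifts to a map of families $E\to E_0$.
\end{prop}

\begin{proof}
Let $E$ be the pull-back of the covering $E_0\to\fM$. Then $f$ lifts to a $G$-homotopy equivalence $(f_1,b)\colon E\to\wtM\times X$. Since $X$ is totally disconnected, the fibers of $b$ are the path components of $E$, and they are contractible. It remains to show that the map $\beta\colon T\to X$ induced by $b$ on a transversal $T$ of $E$ is a local homeomorphism.

A homotopy inverse, restricted to a set $\{p\}\times X$, is a continuous section $s$ of $b$. Each $t\in T$ is joined to $s(\beta(t))$ by a path which depends continuously on $t$. Fix $t_0$, and choose a chart at $s(\beta(t_0))$ with transversal $T'$. Let $\beta'\colon T'\to X$ be induced by $b$, and let $s'$ be $s$ followed by the projection to $T'$. Near $t_0$ the map $\kappa=s'\beta$ is the holonomy along the path at $t_0$, so it is a homeomorphism onto an open set. We have $\beta's'=\mathrm{id}$ and $\beta'\kappa=\beta$. Hence $\kappa^{-1}s'$ is a local inverse of $\beta$.
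\end{proof}

\begin{prop}\label{prop-groupoid}
Suppose that the action on $X$ is minimal, and that $\fN$ is a minimal matchbox manifold with aspherical leaves. Then condition (3) of Theorem~\ref{thm-main3} holds if and only if $\fN\cong E/G$ for a family $E$ with contractible fibers.
\end{prop}

\begin{proof}
Suppose that $\fN=E/G$. Take a small transversal $T\subset E$, and identify it with its image in $\fN$ and with $U=b(T)$. A path in $\fN$ from $u$ to $u'$ lifts to a path from $u$ to $gu'$ for a unique $g\in G$. The fibers are connected and simply connected, so this defines an isomorphism $\Pi_T(\fN)\cong(G\ltimes X)|U$.

Conversely, assume (3), and identify $T$ with $U$. The isomorphism assigns to each class $\gamma\in\Pi_T(\fN)$ an element $c(\gamma)\in G$ with $\gamma(0)=c(\gamma)\gamma(1)$. The map $c$ is locally constant and multiplicative. Let $E$ be the set of pairs $(g,\delta)$, where $g\in G$ and $\delta$ is a homotopy class of paths in $\fN$ starting in $T$, modulo the relation
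$$(g,\gamma*\delta)\sim(g\,c(\gamma),\delta).$$
Let $G$ act on the first coordinate, and put $b(g,\delta)=g\,\delta(0)$.

The endpoint map $E\to\fN$ is onto by minimality, and $G$ acts simply transitively on its point preimages. Sliding $\delta$ into nearby leaves, and extending it within a chart, trivializes $E$ near $\delta(1)$. The transition functions are values of $c$, so they are locally constant. Thus $E$ is a principal $G$-covering of $\fN$, and these trivializations are boxes for $b$.

Let $u\in U$. If $b(g,\delta)=u$, there is a unique $\gamma$ from $u$ to $\delta(0)$ with $c(\gamma)=g$. So each point of $E_u$ has a unique representative $(1,\delta')$. Therefore $E_u$ is the universal cover of the leaf through $u$, which is contractible. Every other fiber is a translate of such a fiber, since $GU=X$.
\end{proof}

\section{The crossed product ring}\label{sec-ring}

In Sections~\ref{sec-ring} to~\ref{sec-surgery} we assume that $G$ is a Farrell--Jones group. Put
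$$R=C(X,\mZ),\qquad A=R\rtimes G.$$
Give $A$ the involution $(rg)^*=w(g)g^{-1}r$, where $w$ is the orientation character of $M$. An $R$-module is the module of sections of a sheaf on $X$, and exactness can be tested on stalks.

For a basis $S$, let $P(S)$ be the $A$-module of compactly supported continuous functions $S\to\mZ$. Its stalk at $x$ is free abelian on $S_x$. If $S=G\times T$ with $T\subset X$ clopen, then $P(S)\cong A\cdot1_T$. Hence every $P(S)$ is finitely generated projective, and every basis is a sub-basis of some $G\times X\times\{1,\dots,r\}$, whose module is $A^r$.

A homomorphism $P(S)\to P(S')$ is an invariant locally constant integer matrix on $S\times_XS'$ with cocompact support. It is therefore a finite sum of homomorphisms, each induced up to sign by an isomorphism between sub-bases. A \emph{signed bijection} is an isomorphism of bases together with an invariant locally constant sign.

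\begin{prop}\label{prop-assembly}
The assembly maps $\bK(R)_{hG}\to\bK(A)$ and $\mL(R)_{hG}\to\mL(A)$ are equivalences. Here $\bK$ is non-connective $K$-theory, and $\mL$ is projective quadratic $L$-theory, with the action twisted by $w$.
\end{prop}

\begin{proof}
Apply Definition~\ref{def-FJ} to the category of finitely generated projective $R$-modules. Since $G$ is torsion-free, its non-trivial virtually cyclic subgroups are infinite cyclic. By the transitivity principle, it suffices to know that the assembly maps for infinite cyclic subgroups are equivalences. In $L^{\langle-\infty\rangle}$-theory this is Ranicki's sequence for twisted Laurent extensions \cite{Ra73}; see also \cite{Lueck}. In $K$-theory it is the vanishing of the twisted Nil-terms, which holds if $R[\mZ^k]$ is regular coherent for all $k\geq0$ \cite{Wald,BL20}.

Now $R[\mZ^k]$ is the union, over the finite clopen partitions of $X$, of finite products of copies of the regular Noetherian ring $\mZ[\mZ^k]$, and it is flat over each of them. A finitely presented module is extended from one of these subrings. So it has a finite resolution by finitely generated projective modules, which is the required condition.

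The same description of $R$ gives $K_i(R)=C(X,K_i(\mZ))$. Thus $\bK(R)$ is connective, and hence so is $\bK(A)$. By the Rothenberg sequences, projective $L$-theory agrees with $L^{\langle-\infty\rangle}$-theory for both $R$ and $A$.
\end{proof}

\begin{prop}\label{prop-K}
The following hold.
\begin{enumerate}
\item For every finitely generated projective $A$-module $Q$, there are bases $S$ and $S'$ with $Q\oplus P(S)\cong P(S')$.
\item If $P(S)\cong P(S')$, then $S\sqcup S''\cong S'\sqcup S''$ for some basis $S''$.
\item Every element of $K_1(A)$ is the class of a signed bijection of some basis.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cB$ be the groupoid of bases and signed bijections. Let $\cF$ be the groupoid of finite coverings $T\to X$, of locally constant degree, and their signed bijections over $X$. Both are symmetric monoidal under disjoint union, and $G$ acts on $\cF$.

The groupoid $\cF$ is a filtered colimit of finite products of copies of the groupoid of finite sets and signed bijections. So the map $\bK(\cF)\to\bK(R)$ is an isomorphism on $\pi_0=C(X,\mZ)$, and is onto $K_1(R)=C(X,\{\pm1\})$. Its cofiber is $1$-connected, and homotopy orbits preserve connectivity. By Proposition~\ref{prop-assembly}, the map $\bK(\cF)_{hG}\to\bK(A)$ is therefore bijective on $\pi_0$ and surjective on $\pi_1$.

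Induction of modules from $R$ to $A$ is covered by the induction functor $T\mapsto G\times T$ from $\cF$ to $\cB$, with the same canonical invariance under $G$. So this map factors as
$$\bK(\cF)_{hG}\longrightarrow\bK(\cB)\longrightarrow\bK(A).$$
The first arrow is onto on $\pi_0$, because every basis is induced. Hence $K_0(\cB)\to K_0(A)$ is bijective, which gives (1) and (2). Also $K_1(\cB)\to K_1(A)$ is onto. The group $K_1(\cB)$ is the colimit of the abelianized automorphism groups of the objects of $\cB$ \cite[Section~IV.4]{Weibel}, and this gives (3).
\end{proof}

\section{Handles and $h$-cobordisms}\label{sec-handles}

All families in this section are smooth. We begin with the Whitney trick. For a map $a\colon\mS^p\times S\to V$, where $S$ is a basis, write $a_s$ for the sphere indexed by $s\in S$.

\begin{lemma}\label{lem-whitney}
Let $V$ be a family of dimension $p+q$ with simply connected fibers, where $p\geq2$ and $q\geq3$.
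\begin{enumerate}
\item Let $a\colon\mS^p\times S\to V$ and $a'\colon\mS^q\times S'\to V$ be transverse embeddings in the interior. If $p=2$, assume that the complement of the image of $a'$ has simply connected fibers. Then after an isotopy of $a$, all intersection points of any two spheres $a_s$ and $a'_{s'}$ have the same sign.
\item Let $p=q$ be even, and let $a\colon\mS^q\times S\to V$ be a self-transverse immersion in the interior. Suppose that distinct spheres have intersection number zero, and that the signed number of double points of each sphere is zero. Then $a$ is regularly homotopic to an embedding.
\end{enumerate}
\end{lemma}

\begin{proof}
The intersection points form a basis. Label each point by the pair of indices of the sheets through it, ordered in case (1) and unordered in case (2). The group $G$ acts freely on labels. In case (2) this is because an element preserving $\{s,s'\}$ has its square fixing $s$, and $G$ is torsion-free. So the labels which occur form a basis, and labelling is a finite covering map. We can therefore match points having the same label and opposite signs, in an invariant and locally constant way, until the unmatched points with any one label have the same sign. In case (2) every point is matched.

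Each sphere contains finitely many marked points. Join matched points by arcs in the two sheets, so that the arcs in any one sphere are disjoint and avoid the other marked points. This gives a family of Whitney circles, indexed by the basis $S''$ of matched pairs. Push each circle off the spheres along a collar. It then bounds a disc in its fiber, which for $p=2$ can be chosen to miss the image of $a'$. Making these choices over $S''$, we obtain a map $D^2\times S''\to V$.

Put this entire map in general position, relative to the collars. It becomes an embedding, since $p+q\geq5$. The interiors of the discs miss the $p$-spheres since $q\geq3$. They miss the $q$-spheres by general position if $p\geq3$, and by construction if $p=2$. Because the signs are opposite, each disc has a neighborhood of the standard Whitney form \cite[Section~6]{Milnor}. Choose these neighborhoods over $S''$, thin enough to be pairwise disjoint, and perform all the Whitney moves simultaneously.
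\end{proof}

A \emph{cobordism} is a family $W$ of dimension $m$ with $\partial W=\partial_0W\sqcup\partial_1W$. A tame Morse function has finitely many critical values, and its critical points form a basis. By the gradient flow and general position, $W$ is obtained from $\partial_0W\times I$ by attaching handles $D^k\times D^{m-k}\times S_k$, for $k=0,\dots,m$ in this order, where the $S_k$ are bases. Let $V_k$ be the level above the $k$-handles. The intersection numbers of attaching spheres with belt spheres make the modules $P(S_k)$ into a chain complex. Its stalk at $x$ computes $H_*(W_x,\partial_0W_x)$. We will use two moves.

\emph{Cancellation.} Let $S\subset S_k$ and $S'\subset S_{k+1}$ be sub-bases. Suppose that the belt spheres of $S$ and the attaching spheres of $S'$ are transverse, and that each sphere of either collection meets the other collection in exactly one point. After a radial isotopy, each attaching sphere of $S'$ misses all handles of $S$ except its partner. The pairs of handles are then disjoint, and each pair is a disc attached along a disc. So $S$ and $S'$ can be removed. Conversely, we can create cancelling pairs indexed by any basis.

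\emph{Addition.} Suppose that $2\leq k\leq m-3$ and that $V_{k-1}$ has connected fibers. Let $S,S'\subset S_k$ be disjoint sub-bases, and let $\varphi\colon P(S)\to P(S')$ be a homomorphism. Then the handles of $S$ can be reattached so that the boundary map on $P(S)$ becomes $\partial+\partial\varphi$. To see this, we may assume that $\varphi$ is induced up to sign by an isomorphism of sub-bases. Join each relevant attaching sphere to a parallel copy of the attaching sphere of its image. By general position, the connecting arcs can be taken embedded, pairwise disjoint, and with interiors disjoint from all the spheres. Form the band sums with the required sign. The parallel copies bound disjoint discs in the level above the handles of $S'$, so in that level the new attaching map is isotopic to the old one.

\begin{lemma}\label{lem-trade}
Let $W$ be a cobordism of dimension $m\geq6$. Suppose that $\partial_0W$ has contractible fibers, and that $W$ has $r$-connected fibers, where $0\leq r\leq m-4$. Then all handles of index at most $r$ can be removed from any handle decomposition, without creating handles of index greater than $r+2$.
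\end{lemma}

\begin{proof}
We remove the $k$-handles for $k=0,\dots,r$ in turn.

Let $k=0$. In each fiber, the $0$-handles and $1$-handles form a connected graph with $\partial_0W_x$ as an extra vertex. The $0$-handles within distance $d$ of this vertex form an invariant open set, so the distance is bounded by cocompactness. The $1$-handles with exactly one foot on $\partial_0W$ form a sub-basis, which maps onto the set of $0$-handles at distance one. A section of this map selects $1$-handles which cancel those $0$-handles. This lowers the maximal distance, and we repeat.

Let $k=1$. For each $1$-handle, take an arc on its boundary parallel to the core, and close it up in the part of $\partial_0W_x$ outside the attaching regions. By general position we obtain an embedding $\mS^1\times S_1\to V_1$ which misses the attaching circles of the $2$-handles, and so also lies in $V_2$. Each circle meets the belt sphere of its own handle once, and meets no other. The fibers of $V_2$ have the same fundamental groups as those of $W$, so they are simply connected. As $\dim V_2\geq5$, the circles bound an embedded family of discs in $V_2$. Near these discs, create cancelling pairs of index $2$ and $3$ whose $2$-handles are attached along the circles. The new $2$-handles cancel the $1$-handles.

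Let $2\leq k\leq r$. The map $\partial\colon P(S_{k+1})\to P(S_k)$ is onto on stalks, so it has a section $\varphi$. Create cancelling pairs of index $k+1$ and $k+2$, indexed by a copy of $S_k$. Add the old $(k+1)$-handles to the new ones according to $\varphi$. The boundary matrix of the new $(k+1)$-handles is now the identity. The level $V_k$ has simply connected fibers. For $k=2$ so does the complement of the belt spheres, which is diffeomorphic to the complement of a family of circles in $\partial_0W$. Apply Lemma~\ref{lem-whitney}(1) with $p=k$ and $q=m-1-k$, and then cancel the $k$-handles.
\end{proof}

\begin{thm}\label{thm-hcob}
Let $W$ be a cobordism of dimension $m\geq6$ such that $W$, $\partial_0W$ and $\partial_1W$ have contractible fibers. Then $W$ is tamely diffeomorphic to $\partial_0W\times I$, relative to $\partial_0W$.
\end{thm}

\begin{proof}
Apply Lemma~\ref{lem-trade} with $r=1$. Then apply it to the dual decomposition with $r=m-4$. Only handles of index $2$ and $3$ remain, and $\partial\colon P(S_3)\to P(S_2)$ is an isomorphism.

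By Proposition~\ref{prop-K}(2), after creating cancelling pairs we can identify both $S_2$ and $S_3$ with $G\times X\times\{1,\dots,j\}$. Then $\partial\in GL_j(A)$. By Proposition~\ref{prop-K}(3), after increasing $j$ there is a signed bijection with the same class in $K_1(A)$ as $\partial$. Use it to re-index and re-orient the $3$-handles. The class of $\partial$ is now zero, so after increasing $j$ again, $\partial$ is a product of elementary matrices. Additions of $3$-handles reduce it to the identity. As in the last step of Lemma~\ref{lem-trade}, we apply Lemma~\ref{lem-whitney}(1) in $V_2$ and cancel all the handles.
\end{proof}

\section{Surgery}\label{sec-surgery}

\subsection{Normal maps}
Let $\cN$ be the Kan $\Delta$-set whose $j$-simplices are the degree one normal maps $F\colon V\to\Delta^j$, where $V$ is a compact topological manifold with collared faces over those of $\Delta^j$. The normal data consist of a stable microbundle $\xi$ over $\Delta^j$ and a stable isomorphism $\tau V\cong F^*(\tau\Delta^j\oplus\xi)$. For a ring with involution $\Lambda$, let $\mL_d(\Lambda)$ be the Kan $\Delta$-set whose $j$-simplices are the $(d+j)$-dimensional quadratic Poincar\'e ads over $\Delta^j$, made of homotopy finite projective complexes. These $\Delta$-sets form the spectrum $\mL(\Lambda)$, and $\pi_j\mL_d(\Lambda)=L_{d+j}(\Lambda)$.

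We quote three facts from the surgery theory of Sullivan, Quinn and Ranicki. See \cite{BRS} for gluing of manifold blocks, \cite{Ra80,LM} for gluing of ads, and \cite{Ra92,KMM} for the quadratic signature.
\begin{enumerate}
\item[(S1)] A transverse degree one normal map to a triangulated manifold $Y$ restricts over the simplices to a $\Delta$-map $Y\to\cN$. Conversely, the blocks of a $\Delta$-map $Y\to\cN$ glue to such a normal map.
\item[(S2)] The quadratic kernel defines a $\Delta$-map $\sigma\colon\cN\to\mL_0(\mZ)$, which is a homotopy equivalence onto the base component. This is the equivalence $\mL_0(\mZ)\simeq\mZ\times\mathrm{G/TOP}$.
\item[(S3)] Poincar\'e ads indexed by the simplices of an oriented triangulated manifold have a union, which is a Poincar\'e complex, or a Poincar\'e ad if the manifold has faces. For the ads obtained by $\sigma$ from a transverse normal map $V\to Y$, the union is the kernel complex of $V\to Y$, and its symmetrization is given by Poincar\'e duality in $V$.
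\end{enumerate}
The constructions in (S1) and (S3) are made simplex by simplex. They therefore apply over $\wtM$, and they commute with $G$.

A \emph{normal map of families} is a face-preserving map $F\colon W\to E_0\times\Delta^j$, with a microbundle $\eta$ over the target and a stable isomorphism $\tau W\cong F^*\eta$. The fibers of $W$ are oriented, $G$ acts on the orientations through $w$, and $F$ has degree one on each fiber. We allow a square in place of $\Delta^j$.

For a Kan $\Delta$-set $Z$, let $C(X;Z)$ be the $\Delta$-set of locally constant functions from $X$ to the simplices of $Z$. It is a filtered colimit of finite powers of $Z$, and it carries an action of $G$. Let $\Gamma(Z)$ be the $\Delta$-set whose $j$-simplices are the equivariant $\Delta$-maps $\wtM\times\Delta^j\to C(X;Z)$. Both constructions preserve homotopy equivalences, the second because $\wtM$ is a free cocompact $G$-complex.

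By Lemma~\ref{lem-product}, the blocks of a transverse normal map of families are locally constant in $x$. So by (S1), the simplices of $\Gamma(\cN)$ correspond to the transverse normal maps of families. A locally constant family of ads over $\mZ$ defines an ad over $R$, and the equivariant union of such ads over $\wtM$ is an ad over $A$. Thus (S3) gives a map
$$\alpha\colon\Gamma(\mL_0(\mZ))\longrightarrow\mL_n(A).$$

\begin{prop}\label{prop-glue}
The map $\alpha$ is a homotopy equivalence.
\end{prop}

\begin{proof}
We identify $\alpha$ with the assembly map. For an open set $U\subset M$ which is a union of open simplices, let $\Gamma_U$ be the spectrum of equivariant maps from $\wtM$ to $C(X;\mL(\mZ))$ which vanish outside the preimage of $U$. The zeroth space of $\Gamma_M$ is $\Gamma(\mL_0(\mZ))$, and $\alpha$ extends to a map $\Gamma_M\to\Omega^n\mL(A)$. The functor $U\mapsto\Gamma_U$ is compactly supported cohomology with local coefficients, so it takes unions to homotopy pushouts. Hence $\Gamma_M$ is the homotopy colimit of the spectra $\Gamma_{\st(\rho)}$, where $\st(\rho)$ runs over the open stars of the simplices $\rho$ of $M$.

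For a $G$-set $O$, let $\bL(O)$ be the $L$-spectrum of the finitely generated projective $O$-graded $A$-modules. These are modules $\bigoplus_{o\in O}P_o$, where each $P_o$ is an $R$-submodule and $gP_o=P_{go}$. We have $\bL(G)\simeq\mL(R)$ and $\bL(\mathrm{pt})=\mL(A)$. This is the functor on $G$-sets which defines the assembly map \cite{BR,DL}.

Let $O_\rho$ be the set of components of the preimage of $\st(\rho)$ in $\wtM$. It is a free transitive $G$-set. A union of ads supported over $\st(\rho)$ is $O_\rho$-graded. So $\alpha$ restricts to a composite
$$\Gamma_{\st(\rho)}\longrightarrow\Omega^n\bL(O_\rho)\longrightarrow\Omega^n\mL(A),$$
naturally in $\rho$. We claim that the first arrow is an equivalence. The star is an open $n$-cell, so we may replace it by one open $n$-simplex inside it. The arrow then becomes the $n$-fold looping of $C(X;\mL(\mZ))\to\mL(R)$. This is an equivalence because $L$-theory commutes with finite products and filtered colimits.

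Finally, the homotopy colimit of the $G$-sets $O_\rho$ is $G$-homotopy equivalent to $\wtM=EG$. So the homotopy colimit of the second arrows is $\Omega^n$ of the assembly map $\mL(R)_{hG}\to\mL(A)$. It is an equivalence by Proposition~\ref{prop-assembly}.
\end{proof}

Let $F\colon W\to E_0\times I$ be a transverse normal map whose two ends have contractible fibers. Applying $\sigma$ and taking the union gives a quadratic Poincar\'e pair over $A$. Its stalks compute the reduced homology of the fibers of $W$ and of its ends. So its boundary is contractible, and it defines a class
$$\theta(W)\in L_{n+1}(A).$$
This class is additive under concatenation. It is also invariant under normal cobordisms which are products on the ends. Indeed, by Lemma~\ref{lem-transverse} such a cobordism can be made transverse over $E_0\times I\times I$, and its union is then an algebraic cobordism with contractible sides. In particular, $\theta$ is defined for normal maps which are transverse only on the ends.

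\begin{prop}\label{prop-normal}
Let $E$ be a family without boundary whose fibers are contractible. Then $\dim E=n$, and there is a normal map $F\colon W\to E_0\times I$ with the following properties: it is the identity normal map of $E_0$ over $0$, its other end is $\partial_1W=E$, and $\theta(W)=0$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem-extend}, there are mutually inverse homotopy equivalences $f\colon E\to E_0$ and $f'\colon E_0\to E$. On each fiber these are proper homotopy equivalences, so $\dim E=n$. Orient the fibers of $E$ so that $f$ has degree one, and put $\eta=f'^*\tau E$. Then $\tau E\cong f^*\eta$. After making $f$ transverse, we have a vertex $v_1$ of $\Gamma(\cN)$. Let $v_0$ be the vertex given by the identity of $E_0$.

By (S2) and Proposition~\ref{prop-glue}, the map $\alpha\sigma\colon\Gamma(\cN)\to\mL_n(A)$ is a homotopy equivalence onto a union of components. Both $\alpha\sigma(v_0)$ and $\alpha\sigma(v_1)$ are contractible complexes, so they lie in the base component. Hence $v_0$ and $v_1$ are joined by an edge, which is a normal map with the required ends. The induced isomorphism $\pi_1(\Gamma(\cN),v_0)\to L_{n+1}(A)$ is given by $\theta$. Concatenating our edge with a suitable loop at $v_0$ therefore makes $\theta$ vanish.
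\end{proof}

\subsection{Surgery to an $h$-cobordism}
We only need to treat dimensions divisible by four. There the self-intersections can be controlled by the intersection form alone.

\begin{prop}\label{prop-surgery}
Suppose that $n+1=2q$, where $q\geq4$ is even, and let $E$ be as in Proposition~\ref{prop-normal}. Then there is a smooth cobordism with contractible fibers whose ends, as tame topological families, are $E_0$ and $E$.
\end{prop}

\begin{proof}
Take $W$ from Proposition~\ref{prop-normal}. By homotopy invariance, $\eta$ is stably the pull-back of $TM$. So Lemma~\ref{lem-smooth} makes $W$ smooth, with a stable isomorphism $TW\cong F^*TM$ representing the normal data. In particular, the fibers of $W$ are stably parallelizable. All the surgeries below take place in the interior of $W$.

\emph{Step 1: surgery below the middle dimension.} Let $0\leq k<q$. Suppose that the fibers of $W$ are $(k-1)$-connected, which is no condition if $k=0$. By Lemma~\ref{lem-trade}, we may assume that there are no handles of index less than $k$. The core of each $k$-handle can be closed up to a sphere in the contractible collar of $\partial_0W_x$. For $k=0$, this means pairing it with a point of the collar. We obtain a map $\mS^k\times S_k\to W$, and we may take it to be an embedding since $2k<2q$. Attaching cells along these spheres makes every fiber $k$-connected.

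By Lemma~\ref{lem-extend}, the restriction of $F$ to the spheres extends over $D^{k+1}\times S_k$. The normal data then give a stable framing of the normal bundle of each sphere. This bundle has rank $2q-k>k$, so the stable framing comes from a framing. Choose such framings over $S_k$, and do surgery on the whole family. The trace is a normal cobordism, so $\theta$ remains zero. The trace has $k$-connected fibers, and it is obtained from the new $W$ by attaching cells of dimension $2q-k\geq k+2$. So the new $W$ has $k$-connected fibers. After $q$ such steps, the fibers of $W$ are $(q-1)$-connected.

\emph{Step 2: the middle form.} Make $F$ transverse relative to the ends, and let $C$ be the quadratic Poincar\'e complex representing $\theta(W)$. Its homology vanishes below degree $q$, as we see on stalks. So $C$ is equivalent to a finite projective complex concentrated in degrees $\geq q$. By duality, it is also equivalent to one concentrated in degrees $\leq q$. Hence $C$ is equivalent to a finitely generated projective module $K$ in degree $q$, with a non-singular quadratic form. The stalk $K_x$ is $H_q(W_x)$, and this is the only non-zero reduced homology group of $W_x$. By (S3), the associated hermitian form $\lambda$ is given on stalks by intersection numbers.

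Since $\theta(W)=0$, the form is stably hyperbolic \cite{Ra80}. That is,
$$(K,\lambda)\oplus H(Q_1)\cong H(Q_2)$$
for some finitely generated projective modules $Q_1$ and $Q_2$, where $H$ denotes the hyperbolic form. Add the hyperbolic form on a complement of $Q_1$ to both sides, and then use Proposition~\ref{prop-K}(1). This lets us assume that $Q_1=P(S')$ and $Q_2=P(S)$ for bases $S'$ and $S$. Take connected sums of $W$ with copies of $\mS^q\times\mS^q$ indexed by $S'$. The fibers remain $(q-1)$-connected and stably parallelizable, and now $(K,\lambda)\cong H(P(S))$.

\emph{Step 3: surgery in the middle dimension.} The Lagrangian $P(S)\subset K$ assigns to each $s\in S$ a class in $H_q(W_{b(s)})=\pi_q(W_{b(s)})$, which is locally constant in $s$. Represent these classes by a self-transverse immersion $a\colon\mS^q\times S\to W$. Distinct spheres have intersection number zero. Since $q$ is even, the double points of a single sphere have signs, and we can introduce local double points of either sign. Do this so that the signed number is zero for each sphere. By Lemma~\ref{lem-whitney}(2), we may then take $a$ to be an embedding.

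The normal bundle of $a_s$ is stably trivial. Its Euler number is the homological self-intersection number of $a_s$, which is zero. For even $q$, such a bundle of rank $q$ over $\mS^q$ is trivial. Choose framings over $S$ and do surgery. Call the result $W'$ and the trace $Z$.

Up to homotopy, $Z_x$ is obtained from $W_x$ by attaching $(q+1)$-cells along the spheres. So its reduced homology is $K_x/\mZ[S_x]$, in degree $q$. It is also obtained from $W'_x$ by attaching $q$-cells indexed by $S_x$. The map
$$H_q(Z_x)\longrightarrow H_q(Z_x,W'_x)=\mZ[S_x]$$
is given by intersection numbers with the spheres $a_s$. It is bijective because the form is $H(P(S))$. Thus $W'_x$ is acyclic. It is simply connected since $q\geq3$, and so it is contractible.
\end{proof}

\section{Proofs of main theorems}\label{sec-proofs}

The preceding sections combine to give the following rigidity statement.

\begin{thm}\label{thm-families}
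Let $M$ be as in Theorem~\ref{thm-main1}. Every tame family $E$ without boundary whose fibers are contractible is tamely homeomorphic to $E_0$.
\end{thm}

\begin{proof}
If $n\equiv3\pmod4$, then $n\geq7$, and the result follows from Proposition~\ref{prop-surgery} and Theorem~\ref{thm-hcob}. The group $G\times\mZ$ is again a Farrell--Jones group. So it suffices to show, for $n\geq5$, that the theorem for $M\times\mS^1$ implies the theorem for $M$.

Let $\mZ$ act trivially on $X$. Then $E\times\mR$ is a family for $G\times\mZ$ with contractible fibers. By assumption there is a tame $(G\times\mZ)$-equivariant homeomorphism $h\colon E\times\mR\to E_0\times\mR$ over $X$. By cocompactness, $h$ changes the real coordinate by a bounded amount. Choose $c$ with $h(E\times[c,\infty))\subset E_0\times(0,\infty)$, and put
$$W=\big(E_0\times[0,\infty)\big)\cap h\big(E\times(-\infty,c]\big).$$
This is a family for $G$, of dimension $n+1\geq6$, whose boundary components are copies of $E_0$ and $E$. Each fiber $W_x$ is a deformation retract of $\wtM\times\mR$, since the rest of that space consists of two product collars. So $W_x$ is contractible. The microbundle $\tau W$ is the restriction of the tangent bundle of $E_0\times\mR$, so $W$ is smoothable by Lemma~\ref{lem-smooth}. By Theorem~\ref{thm-hcob}, its two ends are tamely homeomorphic.
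\end{proof}

\subsection{Proof of Theorem~\ref{thm-main1}}
By Proposition~\ref{prop-he}, the given homotopy equivalence $f$ lifts to a map $(f_1,b)\colon E\to\wtM\times X$, where $E$ is a family with contractible fibers. Give $E$ a tame structure by Lemma~\ref{lem-tame}. Theorem~\ref{thm-families} provides an equivariant homeomorphism $(h_1,b)\colon E\to\wtM\times X$. Since $\wtM$ is the universal free $G$-space, the equivariant maps $f_1$ and $h_1$ are $G$-homotopic. Passing to quotients, we see that $f$ is homotopic to a homeomorphism. \qed

\subsection{Proof of Theorem~\ref{thm-main3}}
Clearly (1) implies (2). By Propositions~\ref{prop-he} and~\ref{prop-groupoid}, (2) implies (3). If (3) holds, then $\fN\cong E/G$ for a family $E$ with contractible fibers, by Proposition~\ref{prop-groupoid}. Lemma~\ref{lem-tame} and Theorem~\ref{thm-families} now give (1). \qed

\subsection{Proof of Theorem~\ref{thm-main2}}
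A simply connected leaf of $\fM$ corresponds to a point of $X$ with trivial stabilizer. The orbit of this point is dense, so no non-trivial element of $G$ is the identity on a non-empty open set. Hence $\Hol_U(\fM)=(G\ltimes X)|U$ for every clopen subset $U$ of the fiber $X$. This also shows that the holonomy covers of the leaves of $\fM$ are copies of $\wtM$. Any other transversal of $\fM$, after shrinking, is carried by holonomy onto such a set $U$.

The hypothesis on $\fN$ says that its leaves are aspherical and that $\Hol_T(\fN)=\Pi_T(\fN)$. So return equivalence of $\fM$ and $\fN$ is exactly condition (3) of Theorem~\ref{thm-main3}. \qed

\section{Examples and counter-examples}\label{sec-examples}

\subsection{Bases and actions}
In dimensions at least five, the theorems apply to every closed manifold of non-positive curvature, whether or not it is locally symmetric. They also apply to every infra-solvmanifold, and to every smooth closed aspherical manifold with hyperbolic or CAT(0) fundamental group. The last class includes manifolds whose universal covers are not homeomorphic to $\mR^n$. Over each of these bases we may suspend an arbitrary action, for instance any subshift. For two bundles, Theorem~\ref{thm-main3} reads as follows.

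\begin{cor}\label{cor-actions}
Let $M_1$ be as in Theorem~\ref{thm-main1}, and let $M_2$ be any closed aspherical manifold. For $i=1,2$, let $G_i=\pi_1(M_i)$ act minimally on a Cantor set $X_i$. The two suspensions are homeomorphic if and only if
$$(G_1\ltimes X_1)|U_1\cong(G_2\ltimes X_2)|U_2$$
for some non-empty clopen sets $U_i\subset X_i$.
\end{cor}

In particular, continuously orbit equivalent free minimal actions of these groups have homeomorphic suspensions. Taking $M_1=\mT^n$ and using \cite{SW}, we also see that the small cocycle hypothesis of \cite{CS} is unnecessary when $n\geq5$.

\subsection{The hypotheses on the leaves}
Theorem~\ref{thm-main2} fails without the simply connected leaf, even for two bundles over the same base. Let $M$ be a product of three closed surfaces of genus two. By \cite[Section~5.3]{CHL}, there are return equivalent solenoids over $M$ which are not homeomorphic. By Corollary~\ref{cor-actions}, they are distinguished by their transformation groupoids.

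Nor can the condition on $\fN$ be dropped. Following \cite[Section~5.3]{CHL}, suspend the same action over $M$ and over $M\#(\mS^2\times\mS^{n-2})$. The two spaces are return equivalent, but only the first has aspherical leaves.

\subsection{Low dimensions}
Applying Theorem~\ref{thm-main1} to $M\times\mT^k$ gives a stable result in every dimension.

\begin{cor}
Let $\fM$ be a Cantor bundle over a closed smooth aspherical $n$-manifold whose fundamental group is a Farrell--Jones group. If a matchbox manifold $\fN$ is homotopy equivalent to $\fM$, then $\fN\times\mT^k$ is homeomorphic to $\fM\times\mT^k$ whenever $n+k\geq5$.
\end{cor}

The preprint \cite{OAI} constructs closed aspherical topological $4$-manifolds with hyperbolic fundamental group which are homotopy equivalent but not homeomorphic. So over topological bases of dimension four the unstable statement fails, already when $X$ is a point. Our arguments do not decide the unstable question for minimal Cantor bundles of dimension at most four. They also leave open the rigidity of aspherical matchbox manifolds which are not homotopy equivalent to Cantor bundles.

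\end{document}
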